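\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1}}

\title{The complexity gap for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $C^{1+\beta}$ diffeomorphism of a closed surface with topological entropy $h$ has at most $\exp(hn+Cn/\log^*n)$ orbit segments of length $n$ which can be told apart at a given resolution, for all large $n$. The iterated logarithm $\log^*$ is the right scale: for every $r\geq2$ there is a $C^r$ diffeomorphism of the torus with zero entropy and at least $\exp(n/(\log^*n)^{3r+6})$ such segments. As an application, some ergodic transformations of zero entropy have no smooth uniquely ergodic model on any surface.
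\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to find out how many orbits a smooth surface diffeomorphism can separate in $n$ steps without having positive topological entropy.

Let $d_n(x,y):=\max_{0\leq i<n}d(f^ix,f^iy)$, and let $s_f(n,\delta)$ be the largest cardinality of a set whose points have pairwise $d_n$--distance greater than $\delta$. Zero entropy means that $\log s_f(n,\delta)=o(n)$ for every $\delta$, and for subshifts nothing better can be said. Which subexponential rates occur for smooth maps is a basic problem in the theory of slow and generalized entropy \cite{KT,CoP}. Surface diffeomorphisms with intermediate growth were constructed in \cite{BKW}.

The closest earlier result in the opposite direction is due to Fayad and Zhang \cite{FZ}, who built on \cite{AFLXZ}. They proved that an area preserving $C^2$ surface diffeomorphism has positive entropy if, at a single time $n$ beyond a tower-type threshold, exponentially many Bowen balls are needed to cover a definite proportion of the area. This leaves three questions:
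\begin{enumerate}[(1)]
\item Is there an effective bound when no area is preserved?
\item Is there an effective bound for $s_f(n,\delta)$, which counts all orbits?
\item Is a tower really needed?
\end{enumerate}
We show that the answer to all three is yes, starting with the simplest statement. Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to get a number which is at most one.

\begin{thm}\label{ThmZero}
If $f$ is a $C^{1+\beta}$ diffeomorphism of a closed surface and $\htop(f)=0$, then there is $C$ such that for every $\delta>0$ and all large $n$,
$$\log s_f(n,\delta)\leq Cn/\log^*n.$$
\end{thm}

This is a special case of a uniform error term in the definition of entropy. Fix a finite atlas on the surface $M$, and let $\mathcal D(\beta,A)$ be the set of diffeomorphisms $f$ such that $f$ and $f^{-1}$ have $C^{1+\beta}$ norm at most $A$.

\begin{thm}\label{ThmUpper}
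There are $C=C(M,\beta,A)$ and $n_0=n_0(M,\beta,A,\delta)$ such that for all $f\in\mathcal D(\beta,A)$ and $n\geq n_0$,
$$\frac1n\log s_f(n,\delta)\leq \htop(f)+\frac{C}{\log^*n}.$$
\end{thm}

One might take $\log^*$ for an artifact of the proof. Our second main result shows that it is not.

\begin{thm}\label{ThmLower}
Let $\delta=1/200$.
\begin{enumerate}[$(1)$]
\item For every integer $r\geq2$ there is a $C^r$ diffeomorphism $f$ of $\T^2$ with $\htop(f)=0$ and $\log s_f(n,\delta)\geq n/(\log^*n)^{3r+6}$ for all large $n$.
\item For every sequence $\omega(n)\to\infty$ there is a $C^\infty$ diffeomorphism $f$ of $\T^2$ with $\htop(f)=0$ and $\log s_f(n,\delta)\geq n/(\log^*n)^{\omega(n)}$ for all large $n$.
\end{enumerate}
\end{thm}

Thus in each class $C^r$, $2\leq r<\infty$, the largest complexity compatible with zero entropy is $\exp(n/(\log^*n)^{\Theta(1)})$. Put differently, a zero entropy map can imitate entropy $\e$ for a time which is a tower of exponentials of height polynomial in $1/\e$, and no longer. Even for $C^\infty$ maps, $\log^*n$ cannot be replaced by any fixed iterate of the logarithm. We do not determine the best power of $\log^*n$.

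The gap has a consequence for smooth models. By the Jewett--Krieger theorem \cite{J,Kr}, every ergodic transformation is isomorphic to a uniquely ergodic homeomorphism. Uniquely ergodic homeomorphisms of the torus can have very rich measurable dynamics \cite{BCL}. For $C^{1+\beta}$ diffeomorphisms of surfaces, Katok's theorem \cite{K} forces the entropy to vanish. This necessary condition is not sufficient.

\begin{thm}\label{ThmModel}
There is an ergodic transformation of zero entropy which is not a factor of $(M,f,\mu)$ for any closed surface $M$, any $C^{1+\beta}$ diffeomorphism $f$ with $\htop(f)=0$, and any $f$--invariant probability measure $\mu$. In particular, it is not isomorphic to a uniquely ergodic $C^{1+\beta}$ surface diffeomorphism.
\end{thm}

Katok's horseshoes \cite{K} come from Pesin theory, which gives no control on the time needed for hyperbolicity to appear. Together with compactness they show that some universal subexponential bound exists, but they give no rate.

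In part 1 we prove Theorem \ref{ThmUpper} without invariant measures. We measure how far the norm of the derivative is from being multiplicative between two time scales, and show that this defect pays for all the complexity which is not produced by horseshoes. The covering estimate is the one behind Ruelle's inequality \cite{R}. Other shadowing and closing lemmas with finite information can be found in \cite{ClP,AFLXZ}, and separate sizes for the stable and unstable directions are used in \cite{S}. As in \cite{FZ}, the tower comes from looking for a good pair of consecutive scales.

In part 2 we prove Theorem \ref{ThmLower}. The examples are limits of conjugates of integrable maps, in the manner of \cite{AK}. To produce large shears by small perturbations we use an idea of Berger, Gourmelon and Helfter \cite{BGH}, and keep track of the time it takes. Part 3 contains the proof of Theorem \ref{ThmModel}.

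\subsection*{Standing assumptions}
$M$ is a closed smooth Riemannian surface, $0<\beta\leq1$, and $\log^+:=\max\{\log,0\}$. The time one map of a vector field $X$ is $\exp(X)$. The three parts use independent notation.

\part{The upper bound}

Fix $f\in\mathcal D(\beta,A)$ and $0<\delta<1$, and let $h:=\htop(f)$. By the chain rule there is $K=K(M,\beta,A)\geq1$ such that for all $m\geq1$, each of the maps $g=f^{\pm m}$ has Lipschitz constant at most $e^{Km}$ and satisfies
\begin{equation}\label{Taylor}
|\exp_{gx}^{-1}(g(\exp_xv))-dg_xv|\leq e^{Km}|v|^{1+\beta}\qquad(|v|\leq e^{-2Km}).
\end{equation}
In particular $h\leq2K$. Throughout this part $m$ is larger than a constant which depends only on $M,\beta,A,\delta$, and
$$g:=f^m,\qquad N:=\lceil\exp(m^8)\rceil.$$

\section{Defects and weak intervals}

Given $x\in M$, write $x_i:=g^i(x)$, $A_i:=dg_{x_i}$ and $\ell_i^{\pm}:=\log^+\|A_i^{\pm1}\|$. For an interval of integers $I=[i,i']$ and a sequence $(c_l)$, let $|I|:=i'-i$ and
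$$c(I)=c[i,i']:=\sum_{i\leq l<i'}c_l.$$

\subsection*{A covering estimate}
Let $r:=\exp(-m^{3/2})$, let $\Gamma$ be a maximal $r$--separated subset of $M$, and choose $\pi:M\to\Gamma$ with $d(x,\pi x)\leq r$. Since $m$ is large,
\begin{equation}\label{Net}
2\#\Gamma\leq e^{m^2},\qquad e^{Km}r^\beta\leq1,\qquad 8e^{Km}r<\delta.
\end{equation}
So $\pi x=\pi y$ implies $d_m(x,y)\leq\delta$.

\begin{lem}\label{LemCover}
Let $P\geq0$. As $x$ ranges over the points with $\min\{\ell^+[0,l],\ell^-[0,l]\}\leq P$, the word $(\pi x_0,\ldots,\pi x_l)$ takes at most $\exp(m^2+9(P+l))$ values.
\end{lem}

\begin{proof}
Suppose $\ell^+[0,l]\leq P$. The integers $k_i:=\lceil\ell_i^+\rceil$ have sum at most $P+l$, so there are at most $2^{P+2l}$ possibilities for them. By (\ref{Taylor}) at $x_i$, the point $\pi x_{i+1}$ is within $(e^{k_i}+2)r$ of $g(\pi x_i)$. By comparing areas, we see that $\pi x_i$ and $k_i$ leave at most $100e^{2k_i}$ possibilities for $\pi x_{i+1}$. This gives at most $\#\Gamma\cdot2^{P+2l}100^le^{2(P+l)}$ words. If $\ell^-[0,l]\leq P$, read the word backwards and use $g^{-1}$.
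\end{proof}

\subsection*{Basic definitions}\mbox{}

\head{Defect:} Let $\Lambda_k(x):=\log^+\|df^k_x\|+\log^+\|(df^k_x)^{-1}\|$. The {\em defect} of $x$ is
$$D(x):=\sum_{i=0}^{N-1}\Lambda_m(x_i)-\Lambda_{mN}(x)\geq0.$$

\head{Stretched points:} $x$ is {\em stretched} if $\|dg_x^N\|>1$ and $\|(dg_x^N)^{-1}\|>1$. Note that
\begin{equation}\label{NotStretched}
x\text{ is not stretched}\ \Longrightarrow\ \min\{\ell^+[0,N],\ell^-[0,N]\}\leq D(x).
\end{equation}

Suppose $x$ is stretched. Let $u_0$ and $s_0$ be unit vectors which are most expanded and most contracted by $dg_x^N$. Define unit vectors $u_i,s_i$ and numbers $a_i,b_i$ by
$$A_iu_i=e^{a_i}u_{i+1},\qquad A_is_i=e^{-b_i}s_{i+1}.$$
Let $\theta_i:=|\sin\measuredangle(u_i,s_i)|$ and
$$w_i:=1+(\ell_i^+-a_i)+(\ell_i^--b_i).$$
Both brackets are non-negative, and $|a_i|,|b_i|\leq Km$. Therefore
\begin{equation}\label{Weights}
1\leq w_i\leq5Km,\qquad -a_i-b_i\leq w_i,\qquad w[0,N]=N+D(x).
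\end{equation}

\head{Weak intervals and good times:} Let $\kappa:=3/\beta$. An interval $I\subset[0,N]$ is {\em weak} for $x$ if
$$\min\{a(I),b(I)\}<\kappa w(I)-m^2.$$
A time $i\in[0,N]$ is {\em good} for $x$ if it is not an endpoint of a weak interval.

\begin{lem}\label{LemWeak}
Suppose $x$ is stretched.
\begin{enumerate}[$(1)$]
\item If $I$ is weak, then $\min\{\ell^+(I),\ell^-(I)\}\leq(\kappa+1)w(I)-m^2$.
\item $|\log(\theta_{i+1}/\theta_i)|\leq w_i$ for all $i$.
\item If $i$ is good, then $\theta_i\geq\exp(-m^4)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\ell^+\leq a+w$ and $\ell^-\leq b+w$. For (2), we have $|\det A_i|\theta_i=e^{a_i-b_i}\theta_{i+1}$, and in dimension two $|\det A_i|=\|A_i\|/\|A_i^{-1}\|$. Hence
$$\log(\theta_{i+1}/\theta_i)=(\log\|A_i\|-a_i)-(\log\|A_i^{-1}\|-b_i),$$
and both brackets lie in $[0,w_i]$.

For (3), take an interval $I\subset[0,N]$ of length $l=m^2+1$ with endpoint $i$. It is not weak, so $a(I),b(I)\geq1$. Thus one of the maps $dg^{\pm l}_{x_i}$ expands one of $u_i,s_i$ by at least $e$ and contracts the other by at least $e$. Its norm is at most $e^{Kml}$, so $|u_i\pm s_i|\geq2e^{-Kml}$. This gives $\theta_i\geq e^{-Kml}\geq\exp(-m^4)$.
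\end{proof}

\section{Shadowing}

The triples $(y,u,s)$, with $u,s$ unit vectors at $y\in M$, form a compact manifold of dimension four. Fix a Riemannian metric on it, and partition it into at most $\exp(m^7)$ sets of diameter at most $\exp(-m^6)$.

\head{Types:} The {\em type} of a good time $i$ is the element containing $(x_i,u_i,s_i)$.

\head{Links:} A {\em link} is a stretched point $x$ together with an interval $[j,j']$ of length greater than $m^2$ whose endpoints are good for $x$. Its {\em points} are $x_j,\ldots,x_{j'-1}$.

\begin{lem}\label{LemShadow}
Consider finitely many links, such that the final type of each is the initial type of the next. Let $y_0,\ldots,y_{L-1}$ be the list of their points, in order. Then there is $z\in M$ such that $d(g^iz,y_i)\leq r$ for $0\leq i<L$.
\end{lem}

\begin{proof}
Shift the indices so that the links occupy consecutive intervals $[j,j']$ of $[0,L]$. For $j\leq i<j'$ we take $u_i,s_i,a_i,b_i,w_i$ from that link. At $i=L$ we take $y_L,u_L,s_L$ from the end of the last link. Give $\R^2$ the maximum norm, put $\Psi_i(\xi,\eta):=\exp_{y_i}(\xi u_i+\eta s_i)$, and write
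$$\Psi_{i+1}^{-1}\circ g\circ\Psi_i(\xi,\eta)=(e^{a_i}\xi,e^{-b_i}\eta)+R_i(\xi,\eta),\qquad R_i=(R_i^1,R_i^2).$$
Let $\rho:=\exp(-m^5)$ and $\e:=\exp(-m^4)$. On a link $[j,j']$ define
$$\sigma_i:=\rho e^{-b[j,i]},\qquad\tau_i:=\rho e^{-a[i,j']}.$$
Since $j$ and $j'$ are good, $a[j,j'],b[j,j']\geq1$ and
\begin{equation}\label{Sizes}
\sigma_i\leq\rho e^{m^2-\kappa w[j,i]},\qquad\tau_i\leq\rho e^{m^2-\kappa w[i,j']}.
\end{equation}

\head{Claim.} {\em If $j\leq i<j'$ and $|z|\leq\sigma_i+\tau_i$, then}
\begin{equation}\label{Remainder}
|R_i(z)|\leq E_i:=\e\bigl(\sigma_ie^{-2w[j,i]}+\tau_ie^{-2w[i,j']}\bigr).
\end{equation}

\noindent{\em Proof.} First use at time $i+1$ the chart given by the same link. By (\ref{Taylor}), the remainder is at most $8\theta_{i+1}^{-1}e^{Km}(\sigma_i^{1+\beta}+\tau_i^{1+\beta})$. By Lemma \ref{LemWeak},
$$\theta_{i+1}^{-1}\leq e^{m^4+5Km}\min\{e^{w[j,i]},e^{w[i,j']}\}.$$
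Bound $\sigma_i^\beta$ and $\tau_i^\beta$ by (\ref{Sizes}). Since $\beta\kappa=3$ and $\rho^\beta=\exp(-\beta m^5)$, the remainder is at most $E_i/2$. If $i+1=j'<L$, we must also pass to the first chart of the next link. The two charts have the same type, so this changes coordinates by at most $\mathrm{const}\cdot\exp(m^4-m^6)$. That is less than $E_i/2$, because in this case $E_i\geq\e\rho e^{-11Km}$. The claim is proved.

\medskip
Next we sum the remainders. For $j\leq l<i\leq j'$, (\ref{Weights}) gives
$$e^{-b[l+1,i]}\sigma_l=e^{b_l}\sigma_i,\qquad e^{-b[l+1,i]}\tau_l=e^{b_l}e^{-(a+b)[l,i]}\tau_i\leq e^{Km}e^{w[l,j']}\tau_i.$$
For $j\leq i\leq l<j'$ it gives
$$e^{-a[i,l+1]}\tau_l=e^{-a_l}\tau_i,\qquad e^{-a[i,l+1]}\sigma_l=e^{-a_l}e^{-(a+b)[i,l]}\sigma_i\leq e^{Km}e^{w[j,l]}\sigma_i.$$
As $w_l\geq1$, it follows that for $j\leq i\leq j'$ both sums
\begin{equation}\label{Sums}
\sum_{j\leq l<i}e^{-b[l+1,i]}E_l,\qquad\sum_{i\leq l<j'}e^{-a[i,l+1]}E_l
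\end{equation}
are at most $2\e e^{Km}(\sigma_i+\tau_i)\leq\frac18(\sigma_i+\tau_i)$.

Let $\mathcal K$ be the compact convex set of sequences $(z_i)_{0\leq i<L}$ with $|z_i|\leq\sigma_i+\tau_i$. Given such a sequence, define $z_i'=(\xi_i',\eta_i')$ by
$$\eta_0'=0,\quad\eta'_{i+1}=e^{-b_i}\eta_i'+R_i^2(z_i),\qquad\xi_L'=0,\quad\xi_i'=e^{-a_i}(\xi'_{i+1}-R_i^1(z_i)).$$
If $|\eta_j'|\leq\rho/2$ at the start of a link, then by (\ref{Sums}) we have $|\eta_i'|\leq\frac12\sigma_i+\frac18(\sigma_i+\tau_i)$ along it. At its end, $|\eta'_{j'}|\leq\frac{\rho}{2e}+\frac\rho4\leq\frac\rho2$. By induction these bounds hold on all links. The same argument, run backwards, bounds $\xi_i'$.

So $(z_i)\mapsto(z_i')$ maps $\mathcal K$ continuously into itself, and by Brouwer's theorem it has a fixed point. For this fixed point, $\Psi_i(z_i)$ is an orbit segment of $g$. By (\ref{Sizes}), it stays within $4\rho e^{m^2}\leq r$ of $y_i$.
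\end{proof}

\section{Counting orbit segments}

\begin{lem}\label{LemLoops}
Fix a type and an integer $l>m^2$. Let $E$ be the set of first points of the links of length $l$ which have this type at both ends. Then $E$ can be divided into at most $e^{mlh}$ sets of $d_{ml}$--diameter at most $\delta$.
\end{lem}

\begin{proof}
Take a maximal subset of $E$ with pairwise $d_{ml}$--distances greater than $\delta/2$. Let $Z$ be its cardinality, and choose a link for each of its points. Any $k$ of these links can be concatenated. By Lemma \ref{LemShadow} and (\ref{Net}), $s_f(kml,\delta/4)\geq Z^k$ for all $k$. Hence $Z\leq e^{mlh}$. By maximality, the closed $d_{ml}$--balls of radius $\delta/2$ around the $Z$ points cover $E$.
\end{proof}

\begin{prop}\label{PropBlock}
There is $C_1=C_1(\beta)$ such that for every $D\geq0$, the set $\{x:D(x)\leq D\}$ can be divided into at most $\exp(mNh+C_1(D+N))$ sets of $d_{mN}$--diameter at most $\delta$.
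\end{prop}

\begin{proof}
The points which are not stretched are handled by (\ref{NotStretched}) and Lemma \ref{LemCover}. To a stretched point $x$ we attach two families of intervals.

\head{Loops:} Let $j_1$ be the first good time, and $j_1'\geq j_1$ the last good time of the same type. Let $j_2$ be the first good time after $j_1'$, let $j_2'$ be the last good time of its type, and so on. The intervals $[j_k,j_k']$ are disjoint and cover the good times. They have different types, so there are at most $\exp(m^7)$ of them. Call a loop {\em long} if its length exceeds $m^2$.

\head{Weak cover:} Choose a minimal family of weak intervals which covers the times that are not good. No member contains another, and no time belongs to three members. So $W_I:=\lceil w(I)\rceil\leq2w(I)$ satisfies $\sum_IW_I\leq4(N+D)$.

\medskip
We record the following information on $x$.
\begin{enumerate}[$\circ$]
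\item The two families. Each is determined by its sets of left and right endpoints, so there are at most $2^{4(N+1)}$ possibilities.
\item The integers $W_I$. There are at most $2^{4(N+D)}$ possibilities.
\item The words $(\pi x_i)_{i\in I}$, for $I$ in the weak cover. By Lemmas \ref{LemCover} and \ref{LemWeak}(1), there are at most $\prod_Ie^{9(\kappa+2)W_I}$ possibilities.
\item The types of the loops, and $\pi x_i$ when $i$ ends a loop or belongs to a loop which is not long. There are at most $\exp(2m^7e^{m^7})\leq e^N$ possibilities.
\item For each long loop, the set of Lemma \ref{LemLoops} which contains its first point. There are at most $e^{mNh}$ possibilities.
\end{enumerate}
If $x$ and $y$ have the same record, then $d_m(x_i,y_i)\leq\delta$ for every $0\leq i<N$.
\end{proof}

\subsection*{Proof of Theorem \ref{ThmUpper}}
Let $k:=\lfloor\frac14\log^*n\rfloor$, and define
$$m_0:=k,\qquad m_{i+1}:=m_i\lceil\exp(m_i^8)\rceil.$$
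If $n\geq n_0(M,\beta,A,\delta)$, then Proposition \ref{PropBlock} applies to every $m_i$. Also $m_{i+1}\leq\exp(\exp m_i)$, so $\log^*m_k\leq2k+\log^*k$, and hence $m_k\leq\log n$. Let $n'$ be the least multiple of $m_k$ with $n'\geq n$, and put
$$L_i(x):=\sum_{0\leq t<n'/m_i}\Lambda_{m_i}(f^{tm_i}x).$$
Then $2Kn'\geq L_0\geq L_1\geq\cdots\geq L_k\geq0$. So for each $x$ there is $i<k$ such that $L_i(x)-L_{i+1}(x)\leq2Kn'/k$. This difference is the sum of the defects, for $m=m_i$, of the $n'/m_{i+1}\leq n'/k$ points $f^{tm_{i+1}}x$.

Round these defects up to integers $D_t$, so that $\sum D_t\leq(2K+1)n'/k$. There are at most $k2^{(2K+2)n'/k}$ possibilities for $i$ and $(D_t)$. Once they are fixed, Proposition \ref{PropBlock}, applied to each $t$, divides the corresponding points into at most
$$\exp\Bigl(n'h+C_1\sum D_t+C_1n'/m_i\Bigr)\leq\exp\bigl(n'h+C_1(2K+2)n'/k\bigr)$$
sets of $d_{n'}$--diameter at most $\delta$. Since $n\leq n'\leq n+\log n$ and $h\leq2K$, the theorem follows. So does Theorem \ref{ThmZero}.\hfill$\Box$

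\part{The examples}

The construction proceeds by stages. At each stage there is a rectangle, and orbits which leave it at suitable heights separate from each other before they come back. At the next stage, orbits make this trip many times in a row, and inside the rectangle we make their height depend each time on a new digit of the initial condition. This takes time, but only an amount proportional to the number of bits read, up to a factor which depends on the order of the stage. The period is exponentiated at each stage, while the time spent per bit grows slowly.

\section{Channels and plugs}

We use coordinates $(\theta,x)$ on $\T^2=\R^2/\Z^2$. Let $\delta:=1/200$ and $p:=1/5$. The index $j$ is at least a large absolute constant $j_0$. Fix a non-increasing sequence $\sigma_j$ with $e^{-j/2}\leq\sigma_j\leq1$, and put
$$\e_j:=j^{-2},\qquad\lambda_j:=\tfrac1{100}j^{-3},\qquad w_j:=\tfrac p2+\e_j.$$
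Note that $\e_j-\e_{j+1}\geq100\lambda_j$. Let $\alpha:\R\to[0,1]$ be smooth and non-decreasing, with $\alpha=0$ near $(-\infty,0]$ and $\alpha=1$ near $[1,\infty)$. All cutoff functions are built from rescaled copies of $\alpha$. Constants $C_r$ depend only on $r$.

\head{Channels:} The {\em channel} of order $j$ is $B_j:=[-\e_j,\e_j]\times[-w_j,w_j]$. Its {\em lane} $x$ is $[-\e_j,\e_j]\times\{x\}$. Let $B_j^+:=[-\e_j-\lambda_j,\e_j+\lambda_j]\times[-w_j,w_j]$.

\head{Stages:} A {\em stage} of order $j$ is a $C^\infty$ diffeomorphism $f_j=H\circ\vf^1\circ H^{-1}$, where $\vf$ is a smooth flow without fixed points and $H$ is a diffeomorphism, together with an integer $q\geq\exp(e^j)$ and positive numbers $v,Q,m$, such that:
\begin{enumerate}[(S1)]
\item On $B_j^+$, $H=\id$ and $\vf$ is generated by $v\partial_\theta$, where $1/\log q\leq v\leq\lambda_j/3$.
\item Every orbit of $\vf$ is closed and contains a lane. Lanes $x,x'$ lie on the same orbit iff $x-x'\in p\Z$. The flow time from $(0,x)$ to $(0,x+p)$ is a constant $\tau_*$ when both are lanes. The period $\tau:\R/p\Z\to\R$ satisfies $\tau\leq Q$ and $|\tau'|,|\tau''|\leq1$.
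\item For every $t\in\R$ there is a set $E(t)=E(t+1)\subset[0,\frac1{100}]$, with at least $e^m$ points, which has the following property. Suppose $a\neq a'$ belong to $E(t)$, and $(vs,x),(vs',x')\in B_j$ satisfy
$$|s-t|,\ |s'-t|,\ |x-a|,\ |x'-a'|\leq1/q.$$
Then their $f_j$--orbits are more than $\delta$ apart at some time when both have left $B_j$ and neither has returned.
\end{enumerate}

A stage of order $j_0$ exists. Take $H=\id$, $v=\lambda_{j_0}/3$, and the flow of $v(\partial_\theta+b(\theta)\partial_x)$, where $b$ is supported in $[\frac14,\frac34]$ and $\int b=p$. Take $Q=5/v$, $E(t)=\{0,\frac1{100}\}$, $m=\log2$, and $q$ large.

From now on we fix a stage of order $j$, and drop the index from $\e,\lambda,w,\sigma$. Let
$$T:=\lceil j^2\sigma^{-1}\log q\rceil,\qquad v':=\lambda/T.$$
Since $\log q\geq e^j$, we have
\begin{equation}\label{Speed}
(\log q)^{-2}\leq v'\leq(\log q)^{-1}\leq\min\{v,e^{-j}\}.
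\end{equation}

\subsection*{Two vector fields}
Let $J:=[-\frac p2+2\e,\frac p2-2\e]$ and $J':=[-c,c]$, where $c:=\frac p2-3\e$. An orbit of $\vf$ through a lane in $J$ contains no other lane.

Fix a diffeomorphism $\gamma:[0,1)\to[0,\infty)$ which equals $s$ near $0$ and $\exp\exp\frac1{1-s}$ near $1$. Define $\psi:\operatorname{int}J\to\R$ by $\psi=\id$ on $J'$ and $\psi(\pm(c+\e s))=\pm(c+\e\gamma(s))$. Let $X$ and $Y$ be the pull-backs by $\psi$ of $x\partial_x$ and $\partial_x$. They are flat at $\partial J$, so they extend by zero, and their $C^r$ norms are at most $C_r\lambda^{-r}$. On $J'$ we have $Y=\partial_x$, and everywhere
\begin{equation}\label{Dilate}
\exp(-aX)\exp(sY)\exp(aX)=\exp(e^{-a}sY).
\end{equation}

\subsection*{Plugs}
A {\em cell} is a rectangle $[\theta_0,\theta_0+\lambda]\times[-w+20\lambda,w-20\lambda]$. Suppose a flow is generated by $v'\partial_\theta$ on a cell. In the coordinates $(x,t)$, where $t:=\theta/v'$, the cell has length $T$, and the time one map is $F(x,t)=(x,t+1)$.

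Let $G$ be a diffeomorphism of the $(x,t)$--plane which commutes with $F$ and is the identity for $x\notin J$. To {\em insert} $G$ in the cell means to replace $F$ by $LFL^{-1}$, where $L$ is a diffeomorphism which equals $\id$ for $x\notin J$ and near the left end of the cell, and equals $G$ near its right end. An orbit which enters the cell along the $F$--orbit of $z$ then leaves it along the $F$--orbit of $G(z)$. The first part of the next lemma is a quantitative form of an argument in \cite[\S3.2]{BGH}.

\begin{lem}\label{LemPlug}
The following maps can be inserted in a cell:
\begin{enumerate}[$(1)$]
\item $G(x,t)=(\exp(s(t)Y)x,t)$, where $s$ is $1$--periodic and $\|s\|_{C^r}\leq C_rq^{jr}$ for all $r\geq0$.
\item $G(x,t)=(x,t+a(x))$, where $a$ is supported in $J$ and $\|a\|_{C^r}\leq C_rq^{4r-j}$ for all $r\geq0$.
\end{enumerate}
This can be done so that, for every $r$ with $\sigma_jj^{3r}\to0$, the $C^r$ distance from the new map to the identity on the cell, in the coordinates $(\theta,x)$, tends to zero as $j\to\infty$.
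\end{lem}

\begin{proof}
Let $t_0$ be the middle of the cell. For (1), let $\Lambda(t):=\sigma T\chi((t-t_0)/T)$, where $\chi$ is a cutoff equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Put
$$L(x,t):=\bigl(\exp(-\Lambda(t)X)\exp(\alpha(t-t_0)s(t)Y)x,\ t\bigr).$$
For $|t-t_0|\geq1$, the map $LFL^{-1}$ acts on $x$ by $\exp((\Lambda(t)-\Lambda(t+1))X)$. This vector field has $C^r$ norm at most $C_r\sigma\lambda^{-r}$ in $(\theta,x)$. For $|t-t_0|\leq2$, by (\ref{Dilate}), it acts by
$$\exp\bigl(e^{-\sigma T}[\alpha(t+1-t_0)-\alpha(t-t_0)]s(t)Y\bigr).$$
Since $e^{-\sigma T}\leq q^{-j^2}$, this vector field has $C^r$ norm at most $C_rq^{jr-j^2}(\lambda v')^{-r}$, which tends to zero by (\ref{Speed}).

For (2), take $L(x,t):=(x,t+\alpha(t-t_0)a(x))$. Its $C^r$ distance to the identity is at most $C_rq^{4r-j}(v')^{-r}$, which tends to zero.
\end{proof}

\section{The inductive step}

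\begin{prop}\label{PropStep}
There is an absolute integer $C_0\geq10$ with the following property. Let $N:=\lfloor q(1-40\e)\rfloor-3$. Every stage of order $j$ is followed by a stage of order $j+1$, with speed $v'$ and parameters
$$q':=(C_0q)^{N+j+2},\qquad Q':=q(Q+500jT),\qquad m':=Nm,$$
such that $f_{j+1}=f_j$ outside $B_j$. For the sequence of stages obtained in this way, $\|f_{j+1}-\id\|_{C^r(B_j)}\to0$ whenever $\sigma_jj^{3r}\to0$.
\end{prop}

The proof occupies this section. Let $x_i:=-\frac p2+4\e+ip/q$. For $-1\leq i\leq N+3$ the interval $|x-x_i|<p/2q$ lies in $J'$. We call it the $i$--th {\em slice}.

\subsection*{Step 1: The new flow}
Let $B^-:=[-\e+20\lambda,\e-20\lambda]\times[-w+20\lambda,w-20\lambda]$. Take a product cutoff $\chi$ which equals $1$ on $B^-$ and vanishes within $10\lambda$ of $\partial B_j$, and replace $v\partial_\theta$ by $((1-\chi)v+\chi v')\partial_\theta$. Inside $B^-$ there is room for seventy cells on each side of $B_{j+1}^+$. We use the following ones, from left to right.
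\begin{enumerate}[(a)]
\item One cell which adjusts the time.
\item Six cells which are kept for plugs.
\item One cell which moves $x$ by the diffeomorphism $d$ defined below.
\item Two cells which move $x$ by $\exp(-x_0Y)$ and then by $\exp((\log q)Z)$. Here $Z$ is $x\partial_x$, cut off outside $[-w_{j+1},w_{j+1}]$ at scale $\lambda$.
\item After $B_{j+1}^+$, two cells which undo (d).
\item One cell which is kept for a plug.
\end{enumerate}

Write $\hat\alpha(\theta):=\alpha((\theta-\theta_0)/\lambda)$ on the cell starting at $\theta_0$. To move $x$ by $\exp(aZ)$ we add $av'\hat\alpha'Z$ to the vector field, and likewise for $Y$. Since $|a|\leq\log q\leq\sigma T$, these terms have $C^r$ norm at most $C_r\sigma\lambda^{-r}$. The effect of (d) is that an orbit which leaves (c) at a height $x$ with $|x-x_0|\leq w_{j+1}/q$ crosses $B_{j+1}$ on the lane $q(x-x_0)$.

For (c), define
$$d(x):=\begin{cases}x+\frac pq\,\alpha\bigl((x+\frac p2)/\lambda\bigr),&x\leq0,\\ d^{-1}(x-p)+p+\frac pq,&0\leq x\leq\frac p2+2\lambda,\\ x,&x\geq\frac p2+2\lambda.\end{cases}$$
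This is a smooth diffeomorphism. It is the translation by $p/q$ on $[-\frac p2+\lambda,\frac p2]$, and
\begin{equation}\label{Drift}
d(d(x)+p)=x+p+p/q\qquad(-w\leq x\leq p-w).
\end{equation}
We let the orbits in (c) follow the curves $\theta\mapsto x+\hat\alpha(\theta)(d(x)-x)$, with $\dot\theta=v'$. This changes the vector field by at most $C_r\lambda^{-2r}/q$ in the $C^r$ norm, for large $j$.

In (a) we replace $dt/d\theta=1/v'$ by $1/v'+\zeta(x)\hat\alpha'(\theta)$, which adds $\zeta(x)$ to the crossing time. On $J$ we take $\zeta=\mathrm{const}-\tau$, with $|\zeta|\leq2$, and we cut $\zeta$ off at scale $\lambda$. The constant is chosen so that every orbit which leaves $B_j$ on a lane in $J$ leaves it again after the same {\em integer} time $Q^*$. Call the resulting flow $\tilde\vf$.

\subsection*{Step 2: The new flow satisfies (S2)}
An orbit of $\tilde\vf$ which enters $B_j$ at height $x$ leaves it at height $d(x)$. Let $e(x)$ be the time this takes in excess of $2\e/v$, and put $e=0$ outside $[-w,w]$. Then $e\leq2\e/v'+2=200jT+2$.

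Follow an orbit which enters at $x\in[-w,p-w)$. It crosses $B_j$, and crosses it again at $d(x)+p$ if this is a lane. By (\ref{Drift}) it then arrives at the entrance at height $x+p/q$. Since $\tau_*$ is constant, this {\em turn} takes the time
$$\Theta(x):=e(x)+e(d(x)+p)+\tau(x+p/q)\leq Q+500jT.$$
Near $x=-w$ we have $e(x)=0$ and $d(x)=x$, so $\Theta$ extends to a smooth $p$--periodic function. If $x+p/q\geq p-w$, then the orbit was at the entrance at height $x+p/q-p$ a time $\tau_*$ earlier, and we start the next turn from there.

Thus turns act on $\R/p\Z$ as the rotation by $p/q$. Every orbit is closed, and meets $B_{j+1}$. Two lanes of $B_{j+1}$ lie on the same orbit iff they differ by a multiple of $p$, and the time from the lane $y$ to the lane $y+p$ is $Q^*$. The new period is
$$\tilde\tau(y)=\sum_{i=0}^{q-1}\Theta\Bigl(x_0+\frac{y+ip}q\Bigr)-\tau_*\leq Q'.$$

For $r\geq2$, let $\|\cdot\|_r$ be the supremum of the derivatives of orders $1,\ldots,r$. The derivative of order $k\geq2$ of $\tilde\tau$ is at most $q^{1-k}\|\Theta\|_k$. Also $\sup|\tilde\tau'|\leq\sup|\tilde\tau''|$, by periodicity. The function $e$ is the integral of the reciprocal of a speed which is at least $v'$, plus $\zeta$ and a constant. So by (\ref{Speed}),
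\begin{equation}\label{Period}
\|\tilde\tau\|_r\leq q^{-1}\|\Theta\|_r\leq C_rq^{-1}(\log q)^{C_r}(1+\|\tau\|_r).
\end{equation}
For $r=2$ and $j_0$ large this is at most one, which completes (S2). Iterating (\ref{Period}) shows that $\|\tau\|_r\to0$ along the sequence of stages, for each $r$. Since $v\leq e^{1-j}$ for $j>j_0$, it follows that the vector field of $\tilde\vf$ has $C^r$ norm at most $C_r\sigma\lambda^{-r}+o(1)$ on $B_j^+$.

\subsection*{Step 3: The plugs}
Fix a smooth $1$--periodic function $\varsigma$ with $|\varsigma|\leq1$ and $\varsigma(\eta)=\eta$ for $|\eta|\leq\frac14$. Let $R:=10q$. Over the $i$--th slice we use the coordinates
$$\xi:=q^4(x-x_i),\qquad\eta:=q^jt,$$
so that the slice is $|\xi|<q^3/10$. Let $\phi(\xi)$ be $\sin2\pi\xi$ times a cutoff which equals $1$ for $|\xi|\leq q^3/100$ and vanishes for $|\xi|\geq q^3/50$. Define
$$U(\xi,\eta):=(\xi,\eta+\phi(\xi)),\qquad S(\xi,\eta):=(\xi+R\varsigma(\eta),\eta),\qquad V:=S^{-1}US.$$
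The maps $U$ and $V$ commute with $F$, and they are supported over a compact part of the slice. Let $W_0:=\id$, and let $W_k:=\cdots UVU$ be the alternating product with $k$ factors.

We visit these maps in the order
$$(k_2,k_3,\ldots,k_{N+1}):=(1,3,5,\ldots,6,4,2),$$
in which each of $1,\ldots,N$ appears once. Put $k_i:=0$ for the other values of $i$. This order returns to the identity, which will keep the entropy zero, and yet it repeats no map on the way back.

Let $W$ be the diffeomorphism which equals $W_{k_i}$ over the $i$--th slice. Let $P$ be the one which equals $W_{k_{i+1}}W_{k_i}^{-1}$ there. Both are the identity elsewhere. If $\varrho(x,t):=(x+p/q,t)$, then
\begin{equation}\label{Cobound}
\varrho PW=W\varrho.
\end{equation}
Since $|k_{i+1}-k_i|\leq2$, over each slice $P$ has the form $U^aV^bU^{a'}$ with $a,b,a'\in\{-1,0,1\}$. Therefore
$$P=U_3\,\tilde S^{-1}\,U_2\,\tilde S\,U_1,\qquad\tilde S(x,t):=(\exp(q^{-4}R\varsigma(q^jt)Y)x,t),$$
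where $U_1,U_2,U_3$ are as in Lemma \ref{LemPlug}(2). Finally, let
$$\Delta(x,t):=(\exp(\varsigma(q^jt)Y)x,t).$$
In the time one map of $\tilde\vf$, insert
$$(G_1,\ldots,G_7):=(\Delta^{-1},U_1,\tilde S,U_2,\tilde S^{-1},U_3,\Delta)$$
in the six cells (b) and the cell (f), in this order. Let $\tilde f$ be the result, and put $f_{j+1}:=H\tilde fH^{-1}$. Then $f_{j+1}=f_j$ outside $B_j$, and $f_{j+1}=\tilde f$ on $B_j$. The last assertion of the proposition follows from Step 2 and Lemma \ref{LemPlug}.

\subsection*{Step 4: The conjugacy}
Let $L_i$ be the map used to insert $G_i$. On the seven cells define
$$\tilde H:=L_iG_{i-1}\cdots G_1\Delta W\quad(1\leq i\leq6),\qquad\tilde H:=L_7W\quad(i=7).$$
Near the ends of the cells these maps commute with $F$. Extend $\tilde H$ along the flow lines from each cell to the next so that it commutes with $\tilde\vf^1$. The definitions match:
\begin{enumerate}[$\circ$]
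\item Between two of the cells (b) this is immediate.
\item At the right end of the sixth cell, $\tilde H=PW$. On its support, the flow to the seventh cell acts by $\varrho$. So we arrive with $\varrho PW\varrho^{-1}=W$, by (\ref{Cobound}).
\item At the right end of the seventh cell, $\tilde H=\Delta W$, which is supported over $J$. Orbits with $x\in J$ reach the first cell at the same height, and $t$ is shifted by the integer $Q^*$. So we arrive with $\Delta W$.
\end{enumerate}
Put $\tilde H=\id$ elsewhere. Then $\tilde H$ is a diffeomorphism and $\tilde f=\tilde H\tilde\vf^1\tilde H^{-1}$. The set $B_{j+1}^+$ is crossed only by flow lines from the slices $-1,0,1$, where $W=\id$. So $f_{j+1}$ satisfies (S1), with the conjugacy $H\tilde H$.

\subsection*{Step 5: The new map satisfies (S3)}
Let $\eta_0\in\R$ and $|\xi_0|\leq2$, and write $(\xi_k,\eta_k):=W_k(\xi_0,\eta_0)$. For $k\leq N$ we have $|\xi_k|\leq2+2RN\leq21q^2$, so the cutoff in $\phi$ plays no role. Put $z_k:=\xi_k$ for even $k$, and $z_k:=\xi_k+R\varsigma(\eta_k)$ for odd $k$. Then
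\begin{equation}\label{Recursion}
\eta_{k+1}=\eta_k+\sin2\pi z_k,\qquad z_{k+1}=z_k+(-1)^kR\varsigma(\eta_{k+1}).
\end{equation}

\head{Claim.} {\em For all $\eta_0$ and $y_1,\ldots,y_N\in[-\frac18,\frac18]$ there is $\xi_0\in[0,1]$ such that $|\varsigma(\eta_k)-y_k|\leq2/R$ for $1\leq k\leq N$.}

\medskip\noindent{\em Proof.} We construct nested intervals $I_k$ of values of $\xi_0$ such that $z_k(I_k)$ has length one and $\eta_k(I_k)$ has length at most $2/R$. Start with $I_0=[0,1]$. Given $I_k$, the interval $\eta_{k+1}(I_k)$ has length at least $2-2/R$. So some subinterval of $I_k$ is mapped by $\eta_{k+1}$ onto an integer translate of $[y_{k+1},y_{k+1}+2/R]$. On this subinterval $R\varsigma(\eta_{k+1})$ varies by $2$ and $z_k$ varies by at most $1$. So $z_{k+1}$ varies by at least $1$, and we can choose $I_{k+1}$ inside it. Any $\xi_0\in I_N$ proves the claim.

\medskip
Fix $t$ and let $\eta_0:=q^jt$. For $x\in J$, the time from $\theta=0$ to the exit of $B_j$ does not depend on $x$. So an orbit of $\tilde\vf^1$ with $\theta/v'\equiv t\pmod1$ in $B^-$ has $\theta/v\equiv t^*\pmod1$ near the exit, where $t^*-t$ is a constant.

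Choose any $a_2,\ldots,a_{N+1}\in E(t^*)$. Apply the claim with $y_{k_i}:=a_i-x_i$, whose absolute value is at most $0.11$. Let $E'(t)$ be the set of lanes $q^{-3}\xi_0\in[0,\frac1{100}]$ obtained in this way, one for each sequence $(a_i)$. The choices can be made $1$--periodic in $t$.

Consider a point $(v's,y)\in B_{j+1}$ with $|s-t|,|y-q^{-3}\xi_0|\leq1/q'$. Its coordinates in the slice $0$ differ from $(\xi_0,\eta_0)$ by at most $q^j/q'$. Choose $C_0$ so that each step of (\ref{Recursion}) has Lipschitz constant at most $C_0q$ in the maximum norm. By the definition of $q'$, the resulting values $\eta_k$ change by at most $1/R$, for all $k\leq N$.

By Step 4, after $i$ turns $(2\leq i\leq N+1)$ the orbit of this point leaves the cell (f) along the $F$--orbit of $\Delta(x_i+q^{-4}\xi_{k_i},q^{-j}\eta_{k_i})$. Its height is
$$x_i+q^{-4}\xi_{k_i}+\varsigma(\eta_{k_i}),$$
which is within $21q^{-2}+3/R\leq1/q$ of $a_i$. Its time coordinate is within $Nq^{-j}+1/q'\leq1/q$ of $t$. Each of these turns lasts the integer time $Q^*$, so all such orbits are near the exit of $B_j$ at the same moments.

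If two sequences $(a_i)$ differ at $i$, then by (S3) for $f_j$ the two orbits are more than $\delta$ apart during the excursion outside $B_j$ which follows turn $i$. They do not return to $B_{j+1}$ before turn $q$. In particular different sequences give different lanes, so $\#E'(t)\geq e^{Nm}$. This proves (S3), and Proposition \ref{PropStep}.\hfill$\Box$

\section{The limit}

\subsection*{Proof of Theorem \ref{ThmLower}}
Let $f_j,q_j,Q_j,m_j,N_j,T_j$ be given by Proposition \ref{PropStep}. Suppose $r\geq2$ and $\sigma_jj^{3r}\to0$. The channels are nested, $f_{j+1}=f_j$ outside $B_j$, and $\|f_{j+1}-\id\|_{C^r(B_j)}\to0$. So $f_j$ converges in $C^r$ to a map $f$. For large $j$, this map equals $f_j$ outside $B_j$ and is $C^1$--close to the identity on $B_j$. It is therefore a local diffeomorphism of degree one, hence a diffeomorphism.

Each $f_j$ has zero entropy, because every ergodic measure of $f_j$ is carried by a circle on which $f_j$ is conjugate to a rotation. If $f$ had positive entropy, it would have a hyperbolic horseshoe \cite{K}, and so would $f_j$ for large $j$. Thus $\htop(f)=0$.

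We estimate the parameters. Constants below do not depend on $j$. First, $q_{j+1}\geq e^{q_j}$ and
$$\frac{\log q_{j+1}}{m_{j+1}}=\Bigl(1+\frac{j+2}{N_j}\Bigr)\Bigl(1+\frac{\log C_0}{\log q_j}\Bigr)\frac{\log q_j}{m_j}.$$
The product of these factors converges, so $\log q_j\leq Cm_j$. Hence $T_j\leq Cj^2\sigma_j^{-1}m_j$, and
$$\frac{Q_{j+1}}{m_{j+1}}=\frac{q_j}{N_j}\cdot\frac{Q_j+500jT_j}{m_j}\leq\Bigl(1+\frac C{j^2}\Bigr)\Bigl(\frac{Q_j}{m_j}+\frac{Cj^3}{\sigma_j}\Bigr).$$
Since $\sigma_j$ is non-increasing, $Q_{j+1}/m_{j+1}\leq Cj^4/\sigma_j$.

Let $Q_j\leq n<Q_{j+1}$, and put $\ell:=Q_{j+1}/q_j$, a bound for the duration of a turn. Orbit segments of $f_j$ outside $B_j$ are orbit segments of $f$. So (S3) gives $s_f(Q_j,\delta)\geq e^{m_j}$. In the same way, by varying only $a_2,\ldots,a_{i+1}$ in Step 5, we get
$$s_f(n,\delta)\geq e^{im_j}\qquad\text{if }i\leq N_j\text{ and }(i+3)\ell\leq n.$$
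Use the first bound if $n\leq8\ell$. Otherwise use the second, with $i=\min\{N_j,\lfloor n/\ell\rfloor-3\}\geq n/2\ell$. In both cases
\begin{equation}\label{Final}
\frac1n\log s_f(n,\delta)\geq\frac{m_j}{8\ell}\geq\frac{m_{j+1}}{8Q_{j+1}}\geq\frac{\sigma_j}{Cj^4}.
\end{equation}
Moreover $n\geq Q_j\geq q_{j-1}$, so $j\leq\log^*n+C$.

For part (1), take $\sigma_j:=\max\{j^{-3r-1},e^{-j/2}\}$. For large $n$, the right hand side of (\ref{Final}) is at least $(\log^*n)^{-3r-6}$.

For part (2), we may assume $\omega\geq0$. Let $\kappa_j:=\frac14\inf_{n\geq j}\omega(n)$ and $\sigma_j:=\max\{j^{-\kappa_j},e^{-j/2}\}$. Then $\sigma_jj^{3r}\to0$ for every $r$, so $f$ is $C^\infty$. For large $n$, the right hand side of (\ref{Final}) is at least $(\log^*n)^{-2\kappa_j-10}\geq(\log^*n)^{-\omega(n)}$.\hfill$\Box$

\part{An application}

\section{Uniquely ergodic models}

Let $b_n:=n/\sqrt{\log^*n}$. For a word $a\in\{0,1\}^n$, let $B(a)$ be the set of $y\in\{0,1\}^\Z$ such that $y_i\neq a_i$ for at most $n/4$ indices $0\leq i<n$. Transformations of zero entropy and nearly exponential complexity are known to exist, see \cite{A,Se}. We include a short proof of the form we need.

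\begin{lem}\label{LemGeneric}
There is an ergodic shift invariant measure $\nu$ on $\{0,1\}^\Z$ with zero entropy, such that $\max_{a\in\{0,1\}^n}\nu(B(a))<e^{-b_n}$ for infinitely many $n$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the compact set of probability measures which are invariant under the shift and under the flip $y\mapsto\bar y$ that exchanges $0$ and $1$. The ergodic measures of zero entropy form a $G_\delta$ subset, because entropy is upper semicontinuous. This subset is dense. Indeed, periodic measures are dense among shift invariant measures, and if the periodic measure of a word $a$ is close to $\nu\in\mathcal P$, then for large $k$ so is that of $a^k\bar a^k$, which lies in $\mathcal P$.

Let $\mathcal U_k\subset\mathcal P$ be the open set where the required inequality holds for some $n\geq k$. Given $\nu\in\mathcal P$, concatenate independent blocks of length $L$ distributed according to $\nu$, and shift by a uniform element of $\{0,\ldots,L-1\}$. The resulting measures $\nu_L\in\mathcal P$ tend to $\nu$. Given the shift, the number of disagreements with $a$ has mean $n/2$, and it is a sum of at most $n/L+2$ independent variables with values in $[0,L]$. By Hoeffding's inequality, $\nu_L(B(a))\leq e^{-n/10L}$ for large $n$. So $\nu_L\in\mathcal U_k$, and $\mathcal U_k$ is dense. The lemma follows from Baire's theorem.
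\end{proof}

\subsection*{Proof of Theorem \ref{ThmModel}}
Suppose the measure $\nu$ of Lemma \ref{LemGeneric} is a factor of $(M,f,\mu)$, where $\htop(f)=0$. Choose compact sets $K_0,K_1$ inside the preimages of $\{y_0=0\}$ and $\{y_0=1\}$, with $\mu(K_0\cup K_1)\geq\frac{15}{16}$. Let $0<2\delta<d(K_0,K_1)$. By Markov's inequality, the set $G_n$ of points which are outside $K_0\cup K_1$ at no more than $n/8$ of the times $0,\ldots,n-1$ has measure at least $\frac12$.

The surface is covered by $s_f(n,\delta)$ sets of $d_n$--diameter at most $2\delta$. The images of two points of $G_n$ in the same set disagree in at most $n/4$ of the first $n$ places. So $s_f(n,\delta)\geq\frac12e^{b_n}$ for infinitely many $n$, which contradicts Theorem \ref{ThmZero}.

Finally, a uniquely ergodic model of $\nu$ would have zero topological entropy, by the variational principle.\hfill$\Box$

\end{document}
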